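\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\lcm}{lcm}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\N{\mathbb N}\def\bP{\mathbb P}\def\bL{\mathbb L}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cS{\mathcal S}\def\cO{\mathcal O}\def\fM{\mathfrak M}
\def\un{{\rm un}}\def\ra{\rightarrow}\def\si{\sigma}
\def\ge{\geqslant}\def\le{\leqslant}\def\git{/\!/}
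\def\an#1{\langle #1\rangle}
\begin{document}
\title{Constructible weights in Donaldson--Thomas theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{s1}

Let $\cA$ be the category of coherent sheaves on a Calabi--Yau 3-fold, or of representations of a quiver with potential, and let $\fM$ be its moduli stack. Joyce \cite{Joyc1} built a calculus of {\it constructible functions\/} on Artin stacks in order to count semistable objects by Euler characteristics, and to find how the counts depend on the stability condition. Any locally constructible function $\nu$ on $\fM$ can serve as a {\it weight\/} in such a count. The counts obey a wall-crossing formula when $\nu$ satisfies the two {\it Joyce--Song identities}, \eqref{js1} and \eqref{js2} below. Bridgeland \cite[\S5]{Brid} isolated these as conditions on an arbitrary $\nu$.

Two solutions are in use. The weight $\nu=1$ gives Joyce's invariants \cite{Joyc2}, and the {\it Behrend function\/} \cite{Behr} gives the generalized Donaldson--Thomas invariants of Joyce and Song \cite{JoSo}. Both are {\it local\/}: $\fM$ is locally a critical locus $\Crit(f)$, and the weight depends only on the singularity of~$f$ and a dimension.

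This paper finds all local solutions. Let $\Lambda\ne0$ be a commutative $\Q$-algebra whose only idempotents are $0,1$. Our main result, Theorem \ref{main}, says that local $\Lambda$-valued weights satisfying the identities for all quivers with potential correspond bijectively to pairs $(H,e)$, where $H$ is a group with $\Z\subseteq H\subseteq\Q$, and $e:\Q/H\ra\Lambda$ is a function with
\begin{equation}
e(-v)=-e(v),\qquad e(u)e(v)+e(v)e(w)+e(w)e(u)=0\quad\text{if }u+v+w=0.
\label{three}
\end{equation}
Each weight is given by an explicit formula on a resolution of $f$. Each satisfies the identities on every Calabi--Yau 3-fold as well, and so defines counting invariants with the Joyce--Song wall-crossing formula. No orientation data are needed.

There are three cases to note. If $e=0$, which is forced when $\Lambda$ is a field, we get Lefschetz numbers of powers of the monodromy. These interpolate between Joyce's weight at $H=\Z$ and Behrend's at $H=\Q$, and are implicit in the motivic theory of Kontsevich and Soibelman \cite{KoSo}. If $H=\Q$ there is no choice of $e$, so the Behrend function is {\it rigid}. It is also the only solution giving deformation invariant counts.

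The weights with $e\ne0$ appear to be new. For $H=\Z$, the universal solution of \eqref{three} takes values in the algebra of {\it modular symbols\/} of Kontsevich, Pestun and Tschinkel \cite{KPT}, of all ranks and levels. Thus Joyce's original invariants are the constant terms of invariants with values in this graded algebra, which is nonzero in every degree, and in degree two involves cusp forms of weight two. The new invariant of a moduli space is {\it not determined by its motivic Donaldson--Thomas invariant\/} (Example \ref{exmot}).

Section \ref{s2} gives background and states the problem precisely. In \S\ref{s3} we classify invariants of function germs that obey the {\it blow-up formula\/} for Milnor fibres, and obtain a ring $\cB$. Section \ref{s4} shows that the Joyce--Song identities amount to this formula together with a product formula, so that there is a {\it universal weight\/} with values in $\cB$. Section \ref{s5} determines $\cB\otimes\Q$ by cutting up polyhedra.

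Several ideas are borrowed. Joyce and Song used the blow-up formula to prove their second identity, and algebraic proofs by equivariant charts are due to Bussi \cite{Buss} and Toda \cite{Toda}. Our formula on a resolution extends that of A'Campo \cite{ACam}, and weak factorization was applied to nearby fibres by Bittner \cite{Bitt}. Polyhedra enter the study of Milnor fibres through Hrushovski--Kazhdan integration \cite{HrKa}, as in Nicaise and Payne \cite{NiPa}. There they are measured by Euler characteristics, whereas we measure them by the symbols of cones from \cite[\S4]{KPT}.

All schemes and stacks are locally of finite type over $\C$, and all coefficient rings are commutative with identity.

\section{Critical loci, moduli stacks and weights}
\label{s2}

Section \ref{s21} collects the facts we need on constructible functions and d-critical loci. Section \ref{s22} defines the weights to be classified.

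\subsection{Constructible functions and d-critical loci}
\label{s21}

Let $X$ be a finite type scheme and $\Gamma$ an abelian group. Write $\CF(X,\Gamma)=\CF(X,\Z)\otimes\Gamma$ for the constructible functions $X(\C)\ra\Gamma$, and $\chi(X,h)\in\Gamma$ for the Euler characteristic weighted by $h$. The pushforward $\phi_*h(y)=\chi(\phi^{-1}(y),h)$ is functorial in $\phi$ \cite{MacP}, \cite[\S3.2]{Joyc1}. If a torus $T$ acts on a separated $X$ preserving $h$, then $\chi(X,h)=\chi(X^T,h)$. For locally constructible functions on stacks and the na\"\i ve Euler characteristic $\chi^{\rm na}$, see \cite[\S4]{Joyc1}.

A {\it d-critical locus\/} \cite{Joyc3} is a scheme $X$ with a section $s$ of a certain sheaf, covered by {\it critical charts\/} $(U,f)$. Here $U$ is smooth, an open subset of $X$ is identified with $\Crit(f)$, the function $f$ vanishes at all points of $\Crit(f)$, and $s$ records $f$ modulo the square of the ideal of $\Crit(f)$. Any critical locus is d-critical, after subtracting critical values. Sections have pullbacks $\phi^\star s$ along arbitrary morphisms $\phi$. We write $(f\boxplus g)(x,y)=f(x)+g(y)$. The following facts are from \cite[Prop.~2.8, \S2.3, Prop.~2.43]{Joyc3}.

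\begin{thm}
\label{dcrit}
Let $(X,s)$ be a d-critical locus.
\begin{itemize}
\item[\rm(a)] If $\phi:Y\ra X$ is smooth then $(Y,\phi^\star s)$ is d-critical. Locally $\phi$ lifts to a smooth map $\Phi:V\ra U$ between charts $(V,f\circ\Phi)$ and $(U,f)$.
\item[\rm(b)] For any two charts at $x$ there is a third which is obtained from each of them, \'etale locally, by replacing $f$ by $f\boxplus z_1^2\boxplus\cdots\boxplus z_n^2$ for some $n$.
\item[\rm(c)] If $X$ is affine and a torus acts preserving $s$ and fixing $x$, there is an equivariant chart $(U,f)$ at $x$ with $U$ affine, $f$ invariant and $\dim U=\dim T_xX$.
\end{itemize}
\end{thm}

A d-critical structure on a stack is a compatible family of d-critical structures on the schemes smooth over it.

\subsection{Local weights and the Joyce--Song identities}
\label{s22}

Throughout, $\cA$ is one of the following:
\begin{itemize}
\item the category of finite-dimensional modules over the Jacobi algebra of a finite quiver with a polynomial potential $W$, or
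\item the category of coherent sheaves on a {\it Calabi--Yau\/ $3$-fold}, that is, a smooth projective 3-fold $X$ with $K_X\cong\cO_X$ and $H^1(\cO_X)=0$.
\end{itemize}
Writing $\hom,\ext^1$ for dimensions, the form
\[
\bar\chi(E,F)=\hom(E,F)-\ext^1(E,F)+\ext^1(F,E)-\hom(F,E)
\]
depends only on the numerical classes of $E,F$ \cite{JoSo}.

The moduli stack $\fM$ has a d-critical structure $s$, and the direct sum map $\oplus:\fM\times\fM\ra\fM$ satisfies
\begin{equation}
\oplus^\star s=s\boxplus s.
\label{add}
\end{equation}
For a quiver, $\fM$ is the union of the stacks $[\Crit(\Tr W)/\prod_i\GL(d_i)]$, and \eqref{add} is additivity of the trace. For a 3-fold, $s$ is the truncation \cite{BBBJ} of the shifted symplectic form of \cite{PTVV}, and \eqref{add} holds as this form is built linearly from the Chern character. See \cite{KPS} for these compatibilities in greater generality.

\begin{dfn}
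\label{weight}
Let $\Lambda$ be a ring. A {\it local weight\/} $\nu$ with values in $\Lambda$ assigns to each d-critical locus $(X,s)$ a locally constructible function $\nu_X:X(\C)\ra\Lambda$, such that $\nu_{\Spec\C}=1$, and for some fixed $\si\in\Lambda$ with $\si^2=1$ we have
\[
\nu_Y=\si^d\,\phi^*\nu_X
\]
whenever $\phi:Y\ra X$ is smooth of relative dimension $d$ and $Y$ carries $\phi^\star s$. The same formula, applied to atlases, defines $\nu$ on d-critical stacks. We write $\nu(E)$ for its value at $E\in\fM(\C)$.

The {\it Joyce--Song identities\/} for $\nu$ on $\cA$ say that for all $E_1,E_2\in\cA$,
\begin{gather}
\nu(E_1\oplus E_2)=\si^{\bar\chi(E_1,E_2)}\nu(E_1)\nu(E_2),
\label{js1}\\
\begin{split}
\chi\bigl(\bP\Ext^1(E_2,E_1),\nu\bigr)&-\chi\bigl(\bP\Ext^1(E_1,E_2),\nu\bigr)\\
&=\bigl(\ext^1(E_2,E_1)-\ext^1(E_1,E_2)\bigr)\,\nu(E_1\oplus E_2),
\end{split}
\label{js2}
\end{gather}
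where on the left $\nu$ is evaluated at the middle term of an extension. We call $\nu$ {\it admissible\/} if they hold for every quiver with potential.
\end{dfn}

These identities are exactly what is needed for integration against $\nu$ to respect the Hall algebra. Take symbols $\lambda^\alpha$ for numerical classes $\alpha$, with
\begin{equation}
\lambda^\alpha\lambda^\beta=\si^{\bar\chi(\alpha,\beta)}\lambda^{\alpha+\beta},\qquad
[\lambda^\alpha,\lambda^\beta]=\si^{\bar\chi(\alpha,\beta)}\bar\chi(\alpha,\beta)\lambda^{\alpha+\beta}.
\label{torus}
\end{equation}
Send a variety $\rho:S\ra\fM$ of objects in class $\alpha$ to $\chi(S,\rho^*\nu)\lambda^\alpha$. Bridgeland \cite[\S5]{Brid} shows that \eqref{js1}--\eqref{js2} make this a Poisson morphism on the semiclassical Hall algebra. He takes $\Lambda=\Z$, but his proof just integrates the identities over pairs $(E_1,E_2)$, and works for any $\Lambda$. Conversely, \eqref{js1}--\eqref{js2} are the Poisson morphism property for the two points~$E_1,E_2$.

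\section{The blow-up formula}
\label{s3}

We now study a single axiom for invariants of function germs. Section \ref{s31} derives two identities from it, \S\ref{s32} finds its universal solution, and \S\ref{s33} makes the group of values into a ring.

\subsection{Blow-up systems}
\label{s31}

\begin{dfn}
A {\it blow-up system\/} $\mu$ with values in an abelian group $\Gamma$ assigns to each regular function $f$ on a smooth variety $U$ a function $\mu_f\in\CF(U_0,\Gamma)$, where $U_0=f^{-1}(0)$, such that:
\begin{itemize}
\item[(i)] $\mu_{f\circ\phi}=\phi^*\mu_f$ for smooth $\phi:V\ra U$.
\item[(ii)] If $\pi$ is the blow-up of a smooth closed subvariety $Z\subset U$ of codimension $c\ge1$, and $x\in Z\cap U_0$, then
\begin{equation}
\chi\bigl(\pi^{-1}(x),\mu_{f\circ\pi}\bigr)=\mu_f(x)+(c-1)\mu_{f|_Z}(x).
\label{blow}
\end{equation}
\end{itemize}
For disconnected $U$ we work on each component.
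\end{dfn}

Constants are blow-up systems, and so is the Euler characteristic of the Milnor fibre.

\begin{prop}
\label{flip}
Let $\mu$ be a blow-up system. Let $T=\C^*$ act on a smooth affine variety $U$, preserving $f$ and fixing $x\in U_0$. Suppose $T_xU=V_0\oplus V_+\oplus V_-$ has weights $0,1,-1$, and put $p=\dim V_+$, $q=\dim V_-$. Let $U^\pm\cong V_\pm$ be the attracting and repelling sets of $x$, and $P^\pm=(U^\pm\setminus\{x\})/T$. Then
\begin{equation}
\mu_f(x)=\mu_{f|_{U^T}}(x),\qquad \chi(P^+,\mu_f)-\chi(P^-,\mu_f)=(p-q)\mu_f(x).
\label{flipeq}
\end{equation}
\end{prop}

\begin{proof}
Note that $\mu_f$ is $T$-invariant by (i). Put $m=\mu_{f|_{U^T}}(x)$. We first show
\begin{equation}
\chi(P^+,\mu_f)-\chi(P^-,\mu_f)=(p-q)m.
\label{flip2}
\end{equation}
By Luna's slice theorem we may suppose $U$ is the base change of $V=T_xU$ along an \'etale map $U\git T\ra V\git T$. Let $Z^\pm\subseteq U$ be the preimage of $V_0\oplus V_\pm$. It is a vector bundle over $U^T$, and $f|_{Z^\pm}$ is pulled back from $U^T$. If $pq=0$ this gives \eqref{flip2}, by (i).

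Otherwise $f$ descends to the smooth varieties $X^\pm=(U\setminus Z^\mp)/T$. These contain the projective bundles $C^\pm=(Z^\pm\setminus U^T)/T$ over $U^T$, in codimensions $q$ and $p$ respectively, with fibres $P^\pm$ over $x$. Blowing up $X^+$ along $C^+$ and $X^-$ along $C^-$ gives the same variety $Y$ over $U\git T$, since when $U=V$ both are $V_0$ times the total space of $\cO(-1,-1)\ra P^+\times P^-$. Integrating \eqref{blow} over $P^+$ and over $P^-$, we find that
\[
\chi(P^+,\mu_f)+p(q-1)m\quad\text{and}\quad\chi(P^-,\mu_f)+q(p-1)m
\]
both equal the integral of $\mu$ over $P^+\times P^-\subset Y$. This proves \eqref{flip2}.

Now apply \eqref{flip2} to the pullback of $f$ to $U\times\C$, with weight 1 on $\C$. This increases $p$ by 1, and replaces $P^+$ by $P^+\amalg U^+$. As $\chi(U^+,\mu_f)=\mu_f(x)$, subtracting gives $\mu_f(x)=m$.
\end{proof}

\subsection{The universal blow-up system}
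\label{s32}

\begin{dfn}
Let $\cS$ be the abelian group generated by an element 1 and {\it symbols\/} $\an N=\an{N_1,\ldots,N_r}$ for $r\ge1$ and $0\ne N\in\N^r$. The relations are that $\an N$ is unchanged by permuting entries or deleting zero entries, and
\begin{equation}
\an{a,b,N'}=\an{a,a+b,N'}+\an{a+b,b,N'}\quad\text{for }a>0,\ b\ge0,
\label{rel}
\end{equation}
where $N'$ is any list of further entries. For $b=0$ this says $\an{a,a,N'}=0$. Hence
\begin{equation}
\cS=\Z\oplus\textstyle\bigoplus_{r,g\ge1}\cS_r^g,
\label{grade}
\end{equation}
where $\cS_r^g$ is spanned by symbols with $r$ positive entries of greatest common divisor $g$.
\end{dfn}

If $N_1>0$ and $n=N_1+\cdots+N_c$ then
\begin{equation}
\an{N_1,\ldots,N_c,N'}=\textstyle\sum_{i=1}^c\an{N_1,\ldots,N_{i-1},n,N_{i+1},\ldots,N_c,N'}.
\label{star}
\end{equation}
This follows by induction on $c$. Expand in the first $c-1$ entries, with sum $n'$. Apply \eqref{rel} to the pair $n',N_c$ in each term. Then recombine, by the inductive hypothesis, the terms containing both $n'$ and~$n$.

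\begin{dfn}
Let $f\ne0$ be a regular function on a smooth variety $U$. A {\it resolution\/} of $f$ is a projective birational morphism $\rho:Y\ra U$, an isomorphism over $U\setminus U_0$, with $Y$ smooth and $Y_0=\rho^{-1}(U_0)$ a normal crossings divisor. In \'etale coordinates at $y\in Y_0$, the function $f\circ\rho$ is a monomial $z^N=z_1^{N_1}\cdots z_r^{N_r}$. Put $t_Y(y)=\an N$, and define
\begin{equation}
\psi_f=\rho_*t_Y,\qquad\mu^\un_f=1-\psi_f\quad\text{in }\CF(U_0,\cS).
\label{mudef}
\end{equation}
For $f=0$ put $\psi_f=0$ and $\mu_f^\un=1$.
\end{dfn}

\begin{thm}
\label{univsys}
The function $\mu^\un_f$ is independent of the resolution, and $\mu^\un$ is a blow-up system. Every blow-up system with values in $\Gamma$ is $\theta\circ\mu^\un$ for a unique homomorphism $\theta:\cS\ra\Gamma$.
\end{thm}

\begin{proof}
Any two resolutions are dominated by a third. By weak factorization \cite[\S1.2]{AbTe}, they are therefore joined by a chain of resolutions in which each step is, in one direction or the other, the blow-up $Y'\ra Y$ of a smooth centre contained in $Y_0$ and having normal crossings with it. At a point of the centre take coordinates with $f=z^N$, centre $z_1=\cdots=z_c=0$, and $N_1>0$. On the fibre $\bP^{c-1}$ the function $t_{Y'}$ is constant on torus orbits. Its integral is the sum of its values at the $c$ coordinate points, which is $\an N$ by \eqref{star}. So $\psi_f$ is well-defined.

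It is enough to check that $\psi$ is a blow-up system, for $f\ne0$. Axiom (i) holds as resolutions pull back along smooth maps. In (ii), if $f|_Z=0$ then a resolution of $f\circ\pi$ is a resolution of $f$, which gives \eqref{blow}. If $f|_Z\ne0$, embedded resolution gives a resolution $\rho:Y\ra U$ in which the strict transform $Z'$ of $Z$ is smooth and transverse to all strata of $Y_0$. Then $Z'\ra Z$ is a resolution of $f|_Z$, with $t_{Z'}=t_Y|_{Z'}$. The blow-up $\beta:Y'\ra Y$ of $Z'$ has normal crossings zero fibre, and $t_{Y'}=\beta^*t_Y$. Now $Y'$ and the blow-up of $U$ agree over $U\setminus U_0$, so they have a common resolution. Pushing forward from it in two ways gives
\[
\pi_*\psi_{f\circ\pi}=\rho_*\beta_*t_{Y'}=\rho_*\bigl(t_Y+(c-1)t_{Z'}\bigr)=\psi_f+(c-1)\psi_{f|_Z}.
\]

Now let $\mu$ be any blow-up system. By (i), its value on zero functions is a constant $\gamma$. Then $\psi'=\gamma-\mu$ is a blow-up system vanishing on zero functions, so $\pi_*\psi'_{f\circ\pi}=\psi'_f$ whenever the centre lies in $U_0$. Put $\theta(1)=\gamma$ and $\theta\an N=\psi'_{z^N}(0)$. This respects permutations and deletion of zeros by (i), and respects \eqref{rel} by blowing up $z_1=z_2=0$. Every $f\ne0$ has a resolution $\rho$ composed of blow-ups of smooth centres in the zero fibres. Hence $\psi'_f=\rho_*\psi'_{f\circ\rho}=\rho_*(\theta\circ t_Y)=\theta\circ\psi_f$. Finally, $\theta$ is unique as the values of $\mu^\un$ generate $\cS$.
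\end{proof}

\subsection{The Thom--Sebastiani product}
\label{s33}

\begin{prop}
\label{ring}
There is a unique ring structure on $\cS$, with identity $1$, such that
\begin{equation}
\mu^\un_{f\boxplus g}(x,y)=\mu^\un_f(x)\,\mu^\un_g(y)\quad\text{whenever }f(x)=g(y)=0.
\label{ts}
\end{equation}
The subgroup $\Z(1-\an1)$ is an ideal, and $\eta=1-\an2$ satisfies $\eta^2=1$.
\end{prop}

\begin{proof}
For fixed $g,y$, the assignment $f\mapsto\mu^\un_{f\boxplus g}(-,y)$ is a blow-up system. By Theorem \ref{univsys}, the left side of \eqref{ts} is thus an additive function of $\mu_f^\un(x)$, and likewise of $\mu_g^\un(y)$. So \eqref{ts} defines a biadditive product, which is commutative, associative and unital because $\boxplus$ is. The value of $\mu^\un$ at any noncritical point is $1-\an1$, and if $x$ is noncritical for $f$ then $(x,y)$ is noncritical for $f\boxplus g$. This gives the ideal. Lastly, $\eta^2$ is the value at 0 for $z_1^2+z_2^2$, which is $uv$ in other coordinates. It equals 1 by the first equation of \eqref{flipeq}.
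\end{proof}

\begin{dfn}
Define $\cB$ to be the quotient ring $\cS/\Z(1-\an1)$. As a group, $\cB=\bigoplus_{r,g\ge1}\cS_r^g$.
\end{dfn}

We shall need a formula for the product. Let $N\in\N^r$ and $M\in\N^s$ have positive entries, and let $d$ be the greatest common divisor of all $r+s$ entries. On the orthant $\R_+^r\times\R_+^s$ put
\[
\alpha(v,w)=N\cdot v,\qquad\beta(v,w)=M\cdot w,\qquad\gamma=\max(\alpha,\beta).
\]
Cut the orthant along the {\it wall\/} $\alpha=\beta$. By toric resolution, choose a projective unimodular fan $\Sigma$ refining this subdivision, in which the unimodular faces $\R_+^r\times0$ and $0\times\R_+^s$ are not subdivided. For a cone $C\in\Sigma$, write $\gamma(C)$ for the list of values of $\gamma$ on its primitive generators, and similarly for other functions.

\begin{prop}
Let $C$ run over the cones of $\Sigma$ of dimension $r+s$, and $D$ over those of dimension $r+s-1$ lying in the wall. Then
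\begin{equation}
\an N\an M=\textstyle\sum_C\an{\gamma(C)}+d\sum_D\bigl(\an{\gamma(D)}-\an{1,\gamma(D)}\bigr).
\label{prod}
\end{equation}
\end{prop}

\begin{proof}
Let $Y\ra\C^{r+s}$ be the toric morphism defined by $\Sigma$. It is an isomorphism where $x^N\ne0$ or $y^M\ne0$. So it is a resolution of each of these monomials, and
\begin{equation}
\an N=\textstyle\sum_C\an{\alpha(C)},\qquad\an M=\sum_C\an{\beta(C)}.
\label{prod1}
\end{equation}
Put $f=x^N+y^M$ and $\delta=\min(\alpha,\beta)$. On the chart of a cone where $\alpha\le\beta$ we have $f=z^\alpha(1+z^{\beta-\alpha})$, writing $z^\alpha$ for the character $\alpha$, and symmetrically where $\beta\le\alpha$. The second factor defines a smooth divisor transverse to all torus orbits, so $Y$ is a resolution of $f$. This divisor meets only orbits of cones in the wall. It cuts each of these in $d$ translates of a codimension one subtorus, as $\beta-\alpha$ is $d$ times a primitive character.

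The fibre of $Y$ over 0 is a union of orbits. Only the fixed points, and the one-dimensional orbits of the cones $D$, contribute to the integral of $t_Y$. Thus
\begin{equation}
\psi_f(0)=\textstyle\sum_C\an{\delta(C)}-d\sum_D\bigl(\an{\gamma(D)}-\an{1,\gamma(D)}\bigr).
\label{prod2}
\end{equation}
By \eqref{ts} we have $\an N\an M=\an N+\an M-\psi_f(0)$. Since $\an{\alpha(C)}+\an{\beta(C)}=\an{\gamma(C)}+\an{\delta(C)}$, equations \eqref{prod1} and \eqref{prod2} give \eqref{prod}.
\end{proof}

\section{The universal admissible weight}
\label{s4}

From now on $\mu^\un$ takes values in $\cB$. In \S\ref{s41} we turn it into a local weight and prove the Joyce--Song identities. Section \ref{s42} shows this weight is universal, and defines the associated invariants.

\subsection{Construction of the weight}
\label{s41}

\begin{dfn}
Let $X$ be a d-critical locus and $(U,f)$ a chart at $x$. Put
\begin{equation}
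\nu^\un_X(x)=\eta^{\dim U}\mu^\un_f(x)\in\cB.
\label{nudef}
\end{equation}
Adding a square to $f$ multiplies both factors by $\eta$. So by Theorem \ref{dcrit}(b) and Proposition \ref{ring} this is independent of the chart. By Theorem \ref{dcrit}(a), $\nu^\un$ is a local weight with $\si=\eta$. By \eqref{ts} it is multiplicative on products.
\end{dfn}

\begin{thm}
\label{ident}
The weight $\nu^\un$ satisfies the Joyce--Song identities for every quiver with potential, and for every Calabi--Yau $3$-fold.
\end{thm}

\begin{proof}
Write $\nu,\mu$ for $\nu^\un,\mu^\un$. Put $E=E_1\oplus E_2$, $h_{ij}=\hom(E_i,E_j)$ and $h=\sum_{i,j}h_{ij}$. Let $T=\C^*\subseteq{\rm Aut}(E)$ scale $E_1$. The slice theorem of Alper, Hall and Rydh \cite[\S1]{AHR} gives an affine $T$-scheme $R$ with a fixed point $x$, and a smooth morphism $[R/T]\ra\fM$ sending $x$ to $E$, under which $B{\rm Aut}(E)$ pulls back to $BT$. Thus $R\ra\fM$ has relative dimension $h$, and induces a $T$-isomorphism $T_xR\cong\Ext^1(E,E)$.

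Take a chart $(U,f)$ on $R$ at $x$ as in Theorem \ref{dcrit}(c). Then
\begin{equation}
\nu=\eta^{h+\dim U}\mu_f\quad\text{on the objects parametrized by }\Crit(f).
\label{id1}
\end{equation}
Proposition \ref{flip} applies, with $V_+=\Ext^1(E_2,E_1)$, $V_-=\Ext^1(E_1,E_2)$ and $V_0=\Ext^1(E_1,E_1)\oplus\Ext^1(E_2,E_2)$.

Near $x$, the family of objects over $R^T=\Crit(f|_{U^T})$ splits into two weight spaces, giving $\kappa:R^T\ra\fM\times\fM$. This morphism is smooth. Indeed, a family of pairs over an affine scheme $S$ is a map $S\times BT\ra\fM$, and since $T$ is reductive, infinitesimal lifting of such maps along the smooth morphism $[R/T]\ra\fM$ is unobstructed. As $T_xR^T=V_0$, the relative dimension of $\kappa$ is $h_{11}+h_{22}$. By \eqref{add}, $(U^T,f|_{U^T})$ is a chart for $\kappa^\star(s\boxplus s)$. Hence
\[
\nu(E_1)\nu(E_2)=\eta^{h_{11}+h_{22}+\dim V_0}\mu_{f|_{U^T}}(x).
\]
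The exponent differs from that in \eqref{id1} by $h_{12}+h_{21}+\dim V_++\dim V_-$, which is $\bar\chi(E_1,E_2)$ modulo 2. So the first equation of \eqref{flipeq} gives \eqref{js1}.

The restriction of ${\rm d}f$ to $U^+\cong V_+$ is an invariant section of an equivariantly trivial bundle with weights $0,\pm1$, so it is polynomial of degree at most 1. Both ${\rm d}f$ and the Hessian vanish at $x$, as $\dim U=\dim T_xR$. Therefore $U^+\subseteq\Crit(f)$.

The resulting family of objects over $U^+$ is a flat graded $\C[V_+]$-module with fibre $E_1\oplus E_2$ at 0, where $E_2$ lies in the degree next above $E_1$. Its lowest degree part generates a subfamily $E_1\otimes\C[V_+]$, with quotient $E_2\otimes\C[V_+]$. By the grading the extension class is a linear map $V_+\ra\Ext^1(E_2,E_1)$. So it equals its derivative at 0, which is the Kodaira--Spencer isomorphism. Thus $P^+=\bP\Ext^1(E_2,E_1)$, compatibly with the maps to $\fM(\C)$. In the same way $P^-=\bP\Ext^1(E_1,E_2)$. Now \eqref{id1} and the second equation of \eqref{flipeq} give \eqref{js2}.
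\end{proof}

\subsection{Universality, and counting invariants}
\label{s42}

\begin{thm}
\label{univ}
For any ring $\Lambda$, the map $\theta\mapsto\theta\circ\nu^\un$ is a bijection from ring homomorphisms $\cB\ra\Lambda$ to admissible weights with values in $\Lambda$.
\end{thm}

\begin{proof}
The map is well-defined by Theorem \ref{ident}, and injective as the values of $\nu^\un$ generate $\cB$. Let $\nu$ be admissible. Define $\mu_f=\si^{\dim U}\nu_{\Crit(f)}$ at critical points in $U_0$, and $\mu_f=0$ at other points of $U_0$. Then $\mu$ satisfies (i), equals 1 on zero functions, and is multiplied by $\si$ when a square is added to $f$, since this does not change the d-critical locus. We shall prove \eqref{blow} and \eqref{ts} for $\mu$. Theorem \ref{univsys} then gives a ring homomorphism $\theta:\cB\ra\Lambda$ with $\mu=\theta\circ\mu^\un$ and $\theta(\eta)=\si$, as required.

We first reduce to polynomials. Given $U,f,Z,x$, shrink $U$ so that it is affine and $Z$ is defined by functions $y_1,\ldots,y_c$ with independent differentials. Embed $U$ in $\C^n\times\C^c$, using the $y_i$ as the last coordinates. Extend $f$ to a polynomial $\tilde f$, and let the polynomials $h_1,\ldots,h_k$ cut out $U$ transversely near $x$. \'Etale locally at $x$ we can identify $\C^{n+c}$ with $U\times\C^k$, preserving the $y_i$, so that the $h_j$ are the coordinates on $\C^k$. Then $\tilde f=f+\sum_ja_jh_j$ for some functions $a_j$. With new variables $w_j$, the polynomial
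\[
F=\tilde f+\textstyle\sum_jw_jh_j=f+\sum_j(w_j+a_j)h_j
\]
is \'etale locally the sum of $f$ and $2k$ squares, near the point $h=0$, $w=-a(x)$ over $x$. Here $\{y=0\}$ corresponds to $Z\times\C^{2k}$. Adding $2k$ squares changes no term of \eqref{blow} or \eqref{ts}. So it suffices to treat polynomials at the origin, and linear centres.

For \eqref{ts}, take two vertices with loops only, and a potential lifting one polynomial at each vertex. If both origins are critical, apply \eqref{js1} to the two one-dimensional modules at the origins. Otherwise both sides of \eqref{ts} vanish.

For \eqref{blow}, let $F(z,y)$ be a polynomial on $\C^m\times\C^c$ with $F(0)=0$, and $Z=\{y=0\}$. If 0 is not critical for $F|_Z$ then all terms vanish, so suppose it is. Take the quiver with vertices $1,2$, loops $z_1,\ldots,z_m$ at 1, arrows $a_1,\ldots,a_c:1\ra2$ and $b:2\ra1$. Let $W$ be a noncommutative lift of $F(z,ba_1,\ldots,ba_c)$. In dimension $(1,1)$ we have $\Tr W=G$, where $G(z,a,b)=F(z,ba)$.

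Let $E_1,E_2$ be the one-dimensional modules at the two vertices on which all arrows vanish. Their nonsplit extensions in the two directions are the critical points of $G$ of the forms $(0,a,0)$ with $a\ne0$, and $(0,0,b)$ with $b\ne0$. The dimensions of the two Ext groups differ by $c-1$. Recalling that $\mu_G$ is zero at noncritical points, and cancelling powers of $\si$, equations \eqref{js1} and \eqref{js2} become
\[
\mu_G(0)=\mu_{F|_Z}(0),\qquad
\chi\bigl(\bP^{c-1},\mu_G(0,-,0)\bigr)-\mu_G(0,0,1)=(c-1)\mu_G(0).
\]
On $\{b\ne0\}$, the function $G$ is the pullback of $F$ by the smooth map $(z,a,b)\mapsto(z,ba)$. On $\{a\ne0\}$ it is the pullback of $F\circ\pi$ by the smooth map $(z,a,b)\mapsto(z,ba,[a])$ to the blow-up. So these equations give \eqref{blow}.
\end{proof}

In particular, admissible weights satisfy the identities on all Calabi--Yau 3-folds. We can now repeat the construction of Joyce and Song, in their notation.

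\begin{dfn}
Let $\nu$ be admissible, with values in a $\Q$-algebra $\Lambda$. Define a map $\Psi_\nu$ from the Hall Lie algebra ${\rm SF}^{\rm ind}_{\rm al}(\fM)$ to $\bigoplus_\alpha\Lambda\,\lambda^\alpha$ as in \cite[\S5.3, \S7.3]{JoSo}, with $\nu$ in place of the Behrend function. For a permissible weak stability condition $\tau$, define $DT_\nu^\alpha(\tau)\in\Lambda$ by
\[
\Psi_\nu\bigl(\bar\epsilon^\alpha(\tau)\bigr)=\si\,DT_\nu^\alpha(\tau)\,\lambda^\alpha .
\]
If all semistable objects in class $\alpha$ are stable, then $DT_\nu^\alpha(\tau)=\si\,\chi^{\rm na}\bigl(\fM_{\rm ss}^\alpha(\tau),\nu\bigr)$.
\end{dfn}

The proof in \cite[Th.~5.14]{JoSo} that this map respects brackets uses only constructibility of the weight and the two identities. So Theorem \ref{ident} gives:

\begin{cor}
The map $\Psi_\nu$ is a Lie algebra morphism for the bracket \eqref{torus}. Hence, whenever Joyce's formula {\rm\cite{Joyc2}} expresses $\bar\epsilon^\alpha(\tilde\tau)$ as a finite sum of iterated brackets of the $\bar\epsilon^{\alpha_i}(\tau)$, with coefficients $\tilde U(\alpha_1,\ldots,\alpha_n;\tau,\tilde\tau)$, we have
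\[
\begin{split}
DT_\nu^\alpha(\tilde\tau)\lambda^\alpha=\sum_{\alpha_1+\cdots+\alpha_n=\alpha}&\si^{n-1}\,\tilde U(\alpha_1,\ldots,\alpha_n;\tau,\tilde\tau)\\[-6pt]
&\cdot\prod_{i=1}^nDT_\nu^{\alpha_i}(\tau)\cdot[[\cdots[\lambda^{\alpha_1},\lambda^{\alpha_2}],\ldots],\lambda^{\alpha_n}].
\end{split}
\]
\end{cor}

\section{Classification by modular symbols}
\label{s5}

It remains to find the ring homomorphisms out of $\cB_\Q=\cB\otimes\Q$. Section \ref{s51} attaches symbols to polyhedra, and \S\ref{s52} uses them to define homomorphisms $\Theta_H$. In \S\ref{s53} we show that these account for everything. Section \ref{s54} gives consequences and examples.

\subsection{Symbols of polyhedra}
\label{s51}

All cones and polyhedra are closed, convex and rational. Call a function on a class of polyhedra in $\R^r$ {\it additive\/} if it vanishes on those of dimension less than $r$, and adds when a polyhedron is cut into finitely many others with disjoint interiors. The next lemma is as in \cite[\S4]{KPT}.

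\begin{lem}
\label{cones}
Let $K\subseteq\R^r$ be a cone. Let $F$ be a function on the unordered bases of $\Z^r$ contained in $K$, with values in an abelian group, such that
\[
F(b_1,b_2,\ldots)=F(b_1,b_1+b_2,\ldots)+F(b_1+b_2,b_2,\ldots).
\]
Then $F$ extends uniquely from unimodular cones to an additive function on polyhedral cones $C\subseteq K$.
\end{lem}

\begin{proof}
Sum $F$ over the $r$-dimensional cones of a unimodular fan with support $C$. The induction proving \eqref{star} shows the sum is unchanged by smooth star subdivision. Any two such fans are related by smooth star subdivisions and their inverses \cite{More,Wlod}. For additivity, use a fan refining the given dissection.
\end{proof}

\begin{dfn}
Let $H$ be a group with $\Z\subseteq H\subseteq\Q$. Define $\cM_H$ to be the commutative $\Q$-algebra generated by elements $e_v$ for $v\in\Q/H$, subject to the relations \eqref{three}. It is graded, with $e_v$ in degree 1. We have $e_0=0$ and $e_v^2=0$, so $\cM_H$ is local with residue field $\Q$. Given $e_{-v}=-e_v$, the second relation of \eqref{three} is equivalent to
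\begin{equation}
e_ae_b=e_{a-b}e_b+e_ae_{b-a}.
\label{man}
\end{equation}

Fix $v\in\Q^r$. To a basis $b_1,\ldots,b_r$ of $\Z^r$ assign $e_{v_1}\cdots e_{v_r}$, where $v=\sum v_ib_i$. By \eqref{man} and Lemma \ref{cones}, this extends to an additive function $C\mapsto e(C,v)$ on cones. It vanishes if $C$ contains a line, as a product fan then gives a factor $e_a+e_{-a}$. For a polyhedron $P\subseteq\R^r$, with tangent cones $C_vP$, define
\[
[P]=\textstyle\sum_{v\in P\cap\Q^r}e(C_vP,v)\in\cM_H.
\]
Only vertices contribute. The function $P\mapsto[P]$ is additive, is invariant under $\GL(r,\Z)\ltimes H^r$, and satisfies $[P\times P']=[P][P']$. The point $\R^0$ has class 1, and the interval from $u$ to $v>u$ has class $e_u-e_v$.

Now let $0\ne N\in\N^r$ have greatest common divisor $g$, and put
\[
\Delta_N=\{v\in\R_+^r:N\cdot v\le1\},\qquad P_N=\{v\in\R_+^r:N\cdot v=1\}.
\]
The hyperplane $N\cdot v=1$ meets $H^r$ exactly when $1/g\in H$. In that case, an origin in $H^r$ and a basis of $\{v\in\Z^r:N\cdot v=0\}$ identify it with $\R^{r-1}$, uniquely up to $\GL(r-1,\Z)\ltimes H^{r-1}$. So $[P_N]$ is defined, of degree $r-1$. Set
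\begin{equation}
A_N=[\Delta_N],\qquad B_N=\begin{cases}g\,[P_N],&1/g\in H,\\0,&\text{otherwise.}\end{cases}
\label{AB}
\end{equation}
\end{dfn}

\subsection{The homomorphisms $\Theta_H$}
\label{s52}

\begin{prop}
\label{Theta}
There is a surjective ring homomorphism $\Theta_H:\cB_\Q\ra\cM_H$ with $\Theta_H\an N=A_N+B_N$ whenever $N$ has positive entries.
\end{prop}

\begin{proof}
Cutting along $v_1=v_2$ shows that $A$ and $B$ satisfy \eqref{rel}. If $N$ has a zero entry then $\Delta_N$ and $P_N$ have a factor $[0,\infty)$, so $A_N=B_N=0$. The case $b=0$ of \eqref{rel} therefore shows that $A$ and $B$ vanish on lists with a repeated positive entry. Thus $\Theta_H$ is well-defined on the group $\cS$, with $\Theta_H(1)=1$. Since $A_1=0$ and $B_1=1$, it descends to $\cB$.

Forgetting the first coordinate identifies $P_{(1,N)}$ with $\Delta_N$. Hence $B_{(1,N)}=A_N$ and $A_{(1,N)}=B_{(1,1,N)}=0$, so that
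\begin{equation}
\Theta_H\bigl(\an N-\an{1,N}\bigr)=B_N.
\label{pyr}
\end{equation}

Apply $\Theta_H$ to \eqref{prod}, noting that $\gamma$ is positive on every ray. Let $g,g'$ be the greatest common divisors of $N,M$. The region $\gamma\le1$ is $\Delta_N\times\Delta_M$, so $\sum_CA_{\gamma(C)}=A_NA_M$. The cones with $\alpha\ge\beta$ dissect its face $P_N\times\Delta_M$, and for these $\gamma(C)$ has greatest common divisor $g$. Treating the other cones likewise gives $\sum_CB_{\gamma(C)}=B_NA_M+A_NB_M$.

On the lattice points of the hyperplane $\alpha=\beta$, the function $\alpha$ has image $l\Z$, where $l=\lcm(g,g')$. Also $dl=gg'$, and $1/l\in H$ if and only if $1/g,1/g'\in H$. As the cones $D$ dissect $P_N\times P_M$, we get $d\sum_DB_{\gamma(D)}=B_NB_M$. By \eqref{pyr} the total is $(A_N+B_N)(A_M+B_M)$, so $\Theta_H$ is multiplicative.

If $u<v$ are Farey neighbours with denominators $a,b$, then $P_{(a,b)}$ is equivalent to the interval from $u$ to $v$. So $e_u-e_v$ lies in the image, by \eqref{pyr}. Every rational is joined to 0 by a chain of Farey neighbours, so $\Theta_H$ is surjective.
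\end{proof}

\begin{prop}
\label{inj}
If $b\in\cB_\Q$ and $\Theta_H(b)=0$ for all $H$, then $b=0$.
\end{prop}

\begin{proof}
We first show that for $H=\Z$, the map $\an N\mapsto[P_N]$ is injective on $\cS_r^1\otimes\Q$. Let $h$ be the last coordinate on $\R^r$. To a basis of $\Z^r$ in the half-space $h\ge0$ assign $\an{h(b_1),\ldots,h(b_r)}$ if all entries are positive, and 0 otherwise. Lemma \ref{cones} applies, by \eqref{rel} and $\an{a,a,N'}=0$. For a polyhedron $P\subseteq\R^{r-1}$, let $\kappa(P)\in\cS_r^1$ be the resulting value on the closed cone over $P\times\{1\}$.

Then $\kappa$ is additive, is invariant under $\GL(r-1,\Z)\ltimes\Z^{r-1}$, and has $\kappa(P_N)=\an N$. It vanishes if $P$ contains a line, since every maximal cone of a product fan then has a generator with $h=0$. These properties imply that
\[
L(e_{v_1}\cdots e_{v_{r-1}})=\kappa\bigl((v_1,\ldots,v_{r-1})+\R_+^{r-1}\bigr)
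\]
respects symmetry, oddness and \eqref{man}. So it defines a linear map $L$ from the degree $r-1$ part of $\cM_\Z$ to $\cS^1_r\otimes\Q$, with $L(e(C,v))=\kappa(v+C)$.

By Brion's theorem \cite[Ch.~6]{Barv}, the indicator function of $P$ is the sum of those of $v+C_vP$ over its vertices $v$, modulo indicator functions of polyhedra containing lines. An additive function respects linear relations among indicator functions, as one sees by cutting along all the hyperplanes involved. Hence $L[P]=\kappa(P)$, and $L$ is the required left inverse.

Rescaling by $g$ shows that $\an N\mapsto B_N$ is injective on $\cS_r^g\otimes\Q$ for $H=\frac1g\Z$. Now let $0\ne b\in\cB_\Q$ have components $b_r^g$ in \eqref{grade}. Choose $r$ minimal, and then $g$ minimal, with $b_r^g\ne0$. For $H=\frac1g\Z$, the degree $r-1$ part of $\Theta_H(b)$ is the image of $b_r^g$ under $B$, which is nonzero.
\end{proof}

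Say $b\in\cB_\Q$ has {\it level\/} $n$ if it is a combination of symbols whose entries all divide $n$. Two facts are clear from \eqref{AB}.

\begin{lem}
\label{level}
Let $b$ have level $n$. Then $\Theta_H(b)$ is a polynomial in the $e_v$ with $v\in\frac1n\Z$. If $H\subseteq H'$ and $H\cap\frac1n\Z=H'\cap\frac1n\Z$, then $\Theta_{H'}(b)$ is the image of $\Theta_H(b)$ under the natural map $\cM_H\ra\cM_{H'}$.
\end{lem}

\subsection{The classification}
\label{s53}

A function $e:\Q/H\ra\Lambda$ satisfying \eqref{three} is the same thing as a homomorphism $\cM_H\ra\Lambda$. Write $\nu_{H,e}$ for the image of $\nu^\un$ under $\Theta_H$ followed by this homomorphism. It is given explicitly by \eqref{mudef}, \eqref{nudef} and \eqref{AB}. Its sign $\si$ is $-1$ if $\frac12\in H$ and $1$ otherwise, and for $a\ge2$ its value on $\Crit(z^a)$ is
\begin{equation}
\si(1-a)\quad\text{if }1/a\in H,\qquad\si\bigl(1+e(1/a)\bigr)\quad\text{if }1/a\notin H.
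\label{za}
\end{equation}

\begin{thm}
\label{main}
Let $\Lambda\ne0$ be a $\Q$-algebra whose only idempotents are $0,1$. Then every admissible weight with values in $\Lambda$ is $\nu_{H,e}$ for a unique group $\Z\subseteq H\subseteq\Q$ and a unique $e:\Q/H\ra\Lambda$ satisfying \eqref{three}. Conversely, each $\nu_{H,e}$ satisfies the Joyce--Song identities for all quivers with potential and all Calabi--Yau $3$-folds.
\end{thm}

\begin{proof}
The converse follows from Theorem \ref{ident} and Proposition \ref{Theta}. By Theorem \ref{univ} and the surjectivity of $\Theta_H$, we must show that each ring homomorphism $\theta:\cB_\Q\ra\Lambda$ factors through $\Theta_H$ for a unique $H$.

Let $\cN\subset\cB_\Q$ be the span of the symbols with at least two positive entries. The constant term of $\Theta_H\an a$ is $a$ if $1/a\in H$, and 0 otherwise. These are linearly independent functions of $H$. So $\cN$ consists of those $b$ for which every $\Theta_H(b)$ has constant term zero, and is an ideal. If $b\in\cN$ has level $n$ then $\Theta_H(b)^n=0$ for all $H$, by Lemma \ref{level} and $e_v^2=0$. Thus $b^n=0$ by Proposition \ref{inj}.

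Comparing constant terms shows that $\an a/a$ is idempotent modulo $\cN$. As $\cN$ is a nil ideal, it lifts to a unique idempotent $\epsilon_a\in\cB_\Q$. By uniqueness $\epsilon_1=1$ and $\epsilon_a\epsilon_{a'}=\epsilon_{\lcm(a,a')}$. Also $\Theta_H(\epsilon_a)$ is 1 if $1/a\in H$ and 0 otherwise, since $\cM_H$ is local. Each $\theta(\epsilon_a)$ is 0 or 1, so there is a unique group $H$ with
\[
1/a\in H\iff\theta(\epsilon_a)=1.
\]
This is the only $H$ for which $\theta$ can factor through $\Theta_H$.

Suppose $\Theta_H(b)=0$, where $b$ has level $n$. The algebra $\cM_H$ is the direct limit of the $\cM_{\frac1k\Z}$ over $1/k\in H$. So by Lemma \ref{level} there is $k$ with $H\cap\frac1n\Z\subseteq\frac1k\Z\subseteq H$ and $\Theta_{\frac1k\Z}(b)=0$. Put
\[
\epsilon=\epsilon_k\textstyle\prod_{a\mid n,\ a\nmid k}(1-\epsilon_a),
\]
so that $\theta(\epsilon)=1$. If $\Theta_{H'}(\epsilon)\ne0$, then $H'$ contains $\frac1k\Z$ and has the same intersection with $\frac1n\Z$, so $\Theta_{H'}(b)=0$ by Lemma \ref{level}. Hence $\Theta_{H'}(\epsilon b)=0$ for every $H'$, and $\epsilon b=0$ by Proposition \ref{inj}. Therefore $\theta(b)=0$.
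\end{proof}

\subsection{Consequences and examples}
\label{s54}

When $e=0$, only symbols with one entry survive in \eqref{mudef}, and we recover the formulae of A'Campo \cite{ACam}. For $H=\frac1k\Z$, the image of $\psi_f(x)$ is the Lefschetz number of the $k$-th power of the monodromy of the Milnor fibre. For $H=\Q$ it is the Euler characteristic of the Milnor fibre, so $\nu_{\Q,0}$ is the Behrend function \cite{Behr}. The constant weight 1 is admissible, and by \eqref{za} it must be $\nu_{\Z,0}$.

\begin{cor}
Let $\nu$ be an admissible weight with values in a $\Q$-algebra $\Lambda$. Each of the following implies that $\nu$ is the Behrend function:
\begin{itemize}
\item[\rm(a)] $\nu$ agrees with the Behrend function modulo nilpotents.
\item[\rm(b)] $\chi\bigl(\Crit(z^a+tz),\nu\bigr)$ is independent of $t\in\C$, for every $a\ge3$.
\end{itemize}
\end{cor}

\begin{proof}
By localizing we may suppose $\Lambda$ is local, so that $\nu=\nu_{H,e}$. Under either hypothesis, the value on $\Crit(z^a)$ is $a-1$ modulo nilpotents for all $a\ge3$. By \eqref{za} this forces $1/a\in H$. So $H=\Q$ and $e=0$.
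\end{proof}

So the Behrend function is forced on us by locality, the Joyce--Song identities and deformation invariance. Like Joyce's invariants and motivic invariants, those from the other weights can jump in families. In contrast to (a), the weight 1 has a very large space of infinitesimal deformations, namely $\Spec\cM_\Z$.

\begin{ex}
In degree 1, $\cM_\Z$ has basis the $e_v$ with $0<v<\frac12$. Its degree $r\ge1$ part splits according to the order $n\ge2$ of the subgroup generated by $v_1,\ldots,v_r$. By \eqref{man} the summands are the groups $\cM_r^-(\Z/n\Z)\otimes\Q$ of \cite{KPT}, which are identified there with cohomology groups of congruence subgroups of $\GL(r,\Z)$. For $r=2$ and $n=p\ge5$ prime the dimension is $(p-5)(p-7)/24$, that of the weight two cusp forms for $\Gamma_1(p)$.

Here is an explicit solution of \eqref{three} with $H=\Z$. Take $\Lambda=\Q[\xi_1,\xi_2,\ldots]/(\xi_j^2)$. Put $e(v)=0$ if the denominator of $v$ is prime to 3. Otherwise write $v=u/3^j$ with $u$ a 3-adic unit, and put $e(v)=\pm\xi_j$ according as $u\equiv\pm1$ modulo 3. If three rationals sum to an integer, the largest $j$ among them occurs either three times, or twice with opposite signs, so \eqref{three} holds. By \eqref{ts} and \eqref{za}, the weight of the critical point of $z_1^3+z_2^9+\cdots+z_r^{3^r}$ is $\prod_{j=1}^r(1+\xi_j)$. In particular, $\cM_\Z$ is nonzero in every degree.
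\end{ex}

\begin{ex}
\label{exmot}
Take the quiver with one vertex and $r$ loops, with potential $z_1^{N_1}\cdots z_r^{N_r}$. In dimension 1 the moduli scheme is $\Crit(z^N)$. The weight is constant on torus orbits, so the universal invariant is $\eta^r(1-\an N)$. These elements and $\eta$, the invariant for one loop with zero potential, generate $\cB$. So different pairs $(H,e)$ give different invariants, and not merely different weights.

Now take $f=x^2y^{2n+1}$ with $n\ge1$. By the formula of Denef and Loeser \cite{DeLo}, the total motivic nearby fibre is $2(\bL-1)+(1-\bL)=\bL-1$, with trivial monodromy. The motivic Donaldson--Thomas invariant in dimension 1 is therefore
\[
\bL^{-1}\bigl([f^{-1}(0)]-(\bL-1)\bigr)=1
\]
for every $n$. On the other hand $P_{(2,2n+1)}$ is the interval from $n/(2n+1)$ to $\frac12$, so our invariant in $\cM_\Z$ is
\[
1-e_{n/(2n+1)}+\text{terms of degree }2,
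\]
and these are all distinct.

Note that $f$ is invariant under a $\C^*$-action with weights $2n+1$ and $-2$. So the first equation of \eqref{flipeq}, which for Milnor fibres holds with arbitrary weights, fails here. The new solutions exist because the splitting of an object as $E_1\oplus E_2$ produces only the weights $0$ and~$\pm1$.
\end{ex}

\end{document}
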